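\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.32in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\A}{\mathcal{A}}

\title{A Short Proof of Non-Divergence of Unipotent Flows on Quotients by Discrete Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a Lie group and $\Gamma$ a discrete subgroup. We show that a unipotent trajectory in $G/\Gamma$ which starts at a point of injectivity radius at least $\delta$ keeps injectivity radius at least $c_\epsilon\delta$ for all but an $\epsilon$ proportion of any initial time interval, where $c_\epsilon$ does not depend on $\Gamma$. Buenger and Zheng proved this for semisimple groups of rank one and their products, under torsion hypotheses on $\Gamma$. Our proof is short and self-contained. It uses no structure theory and needs none of these hypotheses, so it also answers a question of Ratner in general. The same argument gives the uniform dichotomy of Buenger and Zheng for every $G$ and $\Gamma$.
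\end{abstract}

\section{Background and Statements}

Throughout, $G$ is a real Lie group of dimension $k\geqslant1$, $\Gamma$ is a discrete subgroup, and $X=G/\Gamma$. A one-parameter subgroup $\{u_t\}_{t\in\R}$ is called unipotent if every $\Ad_{u_t}$ is unipotent. The study of non-divergence began with the theorem of Margulis \cite{M} that no unipotent trajectory in $\SL(n,\R)/\SL(n,\Z)$ tends to infinity. Dani \cite{D79,D,D2} then showed, eventually for all lattices in Lie groups, that such a trajectory lies in a suitable compact set most of the time. In the space of lattices, Kleinbock and Margulis \cite{KM} and Kleinbock \cite{K} obtained polynomial bounds for the exceptional times.

When $\Gamma$ has infinite covolume, compact sets must be replaced by sets on which the injectivity radius is bounded below. This point of view is due to Ratner \cite[p.~230]{Rat}, whose question is recorded in \cite{BZ} in the following form. We write $m$ for Lebesgue measure.

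\begin{conjecture}\label{conj}
For each unipotent $\{u_t\}_{t\in\R}$, each $g\in G$ and each $\epsilon>0$, some neighborhood $N$ of $e$ satisfies
$$m\big(\{t\in[0,T]:N\cap u_tg\Gamma g^{-1}u_{-t}\neq\{e\}\}\big)<\epsilon T\quad\text{for all large }T.$$
\end{conjecture}

Buenger and Zheng \cite{BZ} proved a uniform version of this for $G$ semisimple of $\R$-rank 1 and $\Gamma$ virtually torsion free. They also treated products of such groups, when the projections of $\Gamma$ contain no nontrivial elliptic elements, and products of copies of $\SL(2,\mathbb C)$. We give a simpler proof of their main theorem, valid without any of these assumptions. Below, $X_\delta$ is the set of points of injectivity radius at least $\delta$, and $r_0$ is a fixed radius on which the exponential map is injective (see Section~\ref{sec:two}). As in the proof given in \cite{BZ}, $\delta$ ranges over $(0,r_0]$.

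\begin{theorem}\label{main}
For every $0<\epsilon<1$ there is $c_\epsilon\in(0,1)$ with the following property. If $\Gamma$ is any discrete subgroup of $G$, $\{u_t\}_{t\in\R}$ is unipotent, $0<\delta\leqslant r_0$ and $x\in X_\delta$, then
$$m\big(\{t\in[0,T]:u_tx\notin X_{c_\epsilon\delta}\}\big)\leqslant\epsilon T\quad\text{for all }T>0.$$
\end{theorem}

Every point lies in some $X_\delta$, so Conjecture~\ref{conj} follows. We know of no earlier proof of it for general $G$ and $\Gamma$. The next theorem concerns a radius that does not depend on the starting point. Its model is \cite[Theorem 2.1]{D2}.

\begin{theorem}\label{uniform}
For every $0<\epsilon<1$ there are explicit constants $\delta_\epsilon,\beta_\epsilon>0$ with the following property. If $\Gamma$ is any discrete subgroup of $G$, $\{u_t\}_{t\in\R}$ is unipotent, $0<\delta<\delta_\epsilon$ and $x=g\Gamma\in X$, then at least one of the following holds.
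\begin{enumerate}
\item[(a)] $m\big(\{t\in[0,T]:u_tx\notin X_\delta\}\big)<\epsilon T$ for all large $T$.
\item[(b)] The group $\{u_t\}_{t\in\R}$ normalizes a nontrivial closed connected abelian subgroup $L$ in which $\Delta=L\cap g\Gamma g^{-1}$ is a lattice. The covolume of $u_t\Delta u_{-t}$ in $L$ is independent of $t$ and less than $(\beta_\epsilon\delta)^{\dim L}$.
\end{enumerate}
\end{theorem}

If $G$ is semisimple, then $L$ is automatically proper. Thus these two theorems contain Theorems 1.1, 1.3, 1.4 and 1.5 of \cite{BZ}.

\begin{remark}
The proof in \cite{BZ} uses a Zassenhaus neighborhood and the Bruhat decomposition to attach one nilpotent group to each excursion into the thin part. It passes to a finite index subgroup, builds a lattice in the Lie algebra, and applies the theorem of Kleinbock and Margulis. Products require a further induction, because one nilpotent group no longer suffices.

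We do not analyze excursions at all. Instead we run a flag argument directly on the \emph{abelian} subalgebras spanned by logarithms of elements of the stabilizer. This family is not closed under sums, but only one kind of sum is needed, namely with a shortest vector. Such sums are available because a shortest element commutes with every small element.
\end{remark}

\begin{remark}
Several ingredients are borrowed. Working with covolumes of logarithms in the Lie algebra follows \cite{BZ}. Protecting a time by a flag goes back to \cite{M}. Properties (i) and (ii) in Section~\ref{sec:flag} are a form of the ``marked points'' of \cite[Theorem 4.1]{KM}, with the weights of \cite{K}. We construct the flags on dyadic intervals, which avoids covering lemmas and finiteness assumptions. A tree of intervals labelled by flags also appears in \cite[\S5]{SW}, and \cite{S} gives another proof of the Kleinbock--Margulis estimate. The commutator argument of Lemma~\ref{comm} is the classical one of Bieberbach and Frobenius, which also underlies the Zassenhaus lemma \cite[Chapter VIII]{R}. For random walks on semisimple groups, an estimate uniform over all discrete subgroups was proved by a different method in \cite{GLM}. None of these results is used as a black box: every lemma we need is proved below.
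\end{remark}

\section{Notations and Preliminaries}\label{sec:two}

Fix a Euclidean norm $\|\cdot\|$ on the Lie algebra $\g$ of $G$. Any other norm would change only the constants. The same symbol denotes the induced norms on the exterior powers of $\g$, and volumes in subgroups of $G$ are taken in the corresponding right invariant metric. Let $\mathfrak b_r$ be the open ball of radius $r$ about $0$ in $\g$. Fix $r_0>0$ such that $\exp$ is injective on $\mathfrak b_{r_0}$. All constants depend only on $G$, the norm and $r_0$, and on $\epsilon$ where indicated.

The stabilizer of $x=g\Gamma$ is $G_x=g\Gamma g^{-1}$. For $0<\delta\leqslant r_0$ put
$$X_\delta=\{x\in X:G_x\cap\exp(\mathfrak b_\delta)=\{e\}\}.$$
We also put
$$\Lambda_x=\{v\in\g:\exp v\in G_x\},\qquad d(x)=\inf\{\|v\|:0\neq v\in\Lambda_x\}.$$
The set $\Lambda_x$ is closed, and $0$ is an isolated point of it because $G_x$ is discrete. Hence $d(x)\in(0,\infty]$, and the infimum is attained when it is finite. Moreover
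$$\Lambda_{hx}=\Ad_h\Lambda_x\quad(h\in G),\qquad\qquad x\in X_\delta\iff d(x)\geqslant\delta .$$

For a discrete subgroup $\Delta$ of $\g$ with basis $v_1,\dots,v_j$, let $\covol(\Delta)=\|v_1\wedge\dots\wedge v_j\|$ be its covolume in its span. We set $\covol(\{0\})=1$ and $H=2^{k(k-1)/2}$. The following two facts are standard.

\begin{lemma}[Hermite]\label{herm}
Let $\Delta$ be a discrete subgroup of $\g$ of rank $j\geqslant1$ whose nonzero vectors have length at least $\lambda>0$. Then $\covol(\Delta)\geqslant\lambda^j/H$, and $\Delta$ has a basis of vectors of length at most $H\lambda^{1-j}\covol(\Delta)$.
\end{lemma}

\begin{proof}
Both claims follow once we find a basis with $\prod_i\|v_i\|\leqslant2^{j(j-1)/2}\covol(\Delta)$. We use induction on $j$, the case $j=1$ being clear. Let $v_1$ be a shortest nonzero vector of $\Delta$, and let $\pi$ be the orthogonal projection onto $v_1^\perp$. Then $\pi(\Delta)$ is discrete of rank $j-1$ and covolume $\covol(\Delta)/\|v_1\|$. Lift the basis of $\pi(\Delta)$ given by induction to vectors $v_2,\dots,v_j\in\Delta$ whose components along $v_1$ have length at most $\|v_1\|/2$. Since $\|v_1\|\leqslant\|v_i\|$, we get $\|v_i\|\leqslant2\|\pi(v_i)\|$ for $i\geqslant2$. Thus $v_1,\dots,v_j$ is the required basis.
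\end{proof}

\begin{lemma}[cf.\ {\cite[Proposition 3.2]{KM}}]\label{poly}
Let $p$ be a polynomial map from $\R$ to a Euclidean space, of degree at most $D$, where $D\geqslant1$. Let $J$ be a bounded interval with $\sup_J\|p\|\geqslant1$. Then for all $\eta>0$,
$$m\big(\{t\in J:\|p(t)\|<\eta\}\big)\leqslant6D\eta^{1/D}m(J).$$
\end{lemma}

\begin{proof}
Let $E$ be the set in question and $h=m(E)/(3D)$. We may assume $h>0$. The $h$-neighborhoods of $D$ points cannot cover $E$, so $E$ contains $D+1$ points at mutual distances at least $h$. Lagrange interpolation at these points gives
$$1\leqslant\sup_J\|p\|\leqslant(D+1)\,\eta\,\big(m(J)/h\big)^D\leqslant\eta\,\big(2m(J)/h\big)^D.$$
Hence $h\leqslant2\eta^{1/D}m(J)$.
\end{proof}

\section{Abelian Linearization}

\subsection{Commutators of small elements}

\begin{lemma}\label{comm}
There is $\kappa\in(0,r_0)$, independent of $\Gamma$, with the following property. Let $x\in X$, let $v$ be a shortest nonzero vector of $\Lambda_x$, and let $w\in\Lambda_x$. If $\|v\|,\|w\|\leqslant\kappa$, then $[v,w]=0$.
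\end{lemma}

\begin{proof}
For $a,b\in\g$ near $0$, the map
$$Z(a,b)=\log\big(\exp(a)\exp(b)\exp(-a)\exp(-b)\big)$$
is smooth, and it vanishes when $a=0$ or $b=0$. Therefore $Z(a,b)=\int_0^1\!\int_0^1\partial_s\partial_tZ(sa,tb)\,ds\,dt$, and so $\|Z(a,b)\|\leqslant C\|a\|\|b\|$ near the origin, for some constant $C$. Choose $\kappa<\min(r_0,1/C)$ so small that, whenever $\|a\|,\|b\|\leqslant\kappa$, this inequality holds, $e^{\ad a}b\in\mathfrak b_{r_0}$, and the operator
$$\Phi(a)=\sum_{i\geqslant0}\frac{(\ad a)^i}{(i+1)!}$$
is invertible.

Since $G_x$ is a group, $Z(v,w)\in\Lambda_x$. This vector is shorter than $v$, so it is zero. Thus $\exp(e^{\ad v}w)=\exp(v)\exp(w)\exp(-v)=\exp(w)$. By injectivity of $\exp$ on $\mathfrak b_{r_0}$, we get $0=e^{\ad v}w-w=\Phi(v)[v,w]$. Hence $[v,w]=0$.
\end{proof}

\subsection{$x$-rational abelian subalgebras}

From now on, fix $x\in X$ and a unipotent one-parameter subgroup $\{u_t\}_{t\in\R}$.

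\begin{definition}
An abelian subalgebra $V\subseteq\g$ is $x$-rational if it is spanned by $V\cap\Lambda_x$. We write $\A$ for the set of these subalgebras, including $\{0\}$.
\end{definition}

Let $V\in\A$. The restriction of $\exp$ to $V$ is a homomorphism, so $V\cap\Lambda_x$ is an additive group. It spans $V$ and has $0$ as an isolated point, so it is a lattice in $V$. Define
$$f_V(t)=\covol\big(\Ad_{u_t}(V\cap\Lambda_x)\big).$$

\begin{lemma}\label{cov}
Let $V\in\A$.
\begin{enumerate}
\item[(1)] The function $f_V$ is the norm of a polynomial map of degree at most $k^2$.
\item[(2)] If $v\in\Lambda_x\setminus V$ and $[v,V]=0$, then $V+\R v\in\A$ and
$$f_{V+\R v}(t)\leqslant f_V(t)\,\|\Ad_{u_t}v\|\quad\text{for all }t.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\Ad_{u_t}=e^{tN}$ with $N$ nilpotent, and this is a polynomial in $t$ of degree less than $k$. If $v_1,\dots,v_j$ is a basis of $V\cap\Lambda_x$, then $f_V(t)=\|\Ad_{u_t}v_1\wedge\dots\wedge\Ad_{u_t}v_j\|$.

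(2) The space $V+\R v$ is abelian and is spanned by elements of $\Lambda_x$. The lattice $(V+\R v)\cap\Lambda_x$ contains $(V\cap\Lambda_x)+\Z v$ with finite index. The image of the latter group under $\Ad_{u_t}$ has covolume at most $f_V(t)\|\Ad_{u_t}v\|$.
\end{proof}

\section{Non-Divergence: Arbitrary Lie Groups}

\subsection{Quantitative non-divergence}\label{sec:flag}

Both theorems follow from the next estimate.

\begin{proposition}\label{key}
Let $T>0$, $0<\eta\leqslant1$ and $0<\rho\leqslant\kappa\eta^{k-1}/H$. Suppose that
\begin{equation}\label{hyp}
\sup_{t\in[0,T]}f_V(t)>\rho^{\dim V}\quad\text{for every nonzero }V\in\A.
\end{equation}
Then
$$m\big(\{t\in[0,T]:d(u_tx)<\eta\rho\}\big)\leqslant12k^3\eta^{1/k^2}T.$$
\end{proposition}

\begin{proof}
Put $\psi_V=f_V/\rho^{\dim V}$, so that $\psi_{\{0\}}\equiv1$. A \emph{flag} is a subset of $\A$ that contains $\{0\}$ and is totally ordered by inclusion. It has at most $k$ nonzero members.

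\medskip
\noindent\emph{Step 1: choosing flags.}
Consider the half-open dyadic subintervals $J$ of $J_0=[0,T)$. For $J\neq J_0$, let $J^*$ be the dyadic interval of twice the length that contains $J$. Set
$$\A(J)=\{V\in\A:\psi_V\leqslant1\text{ on }J\}.$$
Then $\A(J^*)\subseteq\A(J)$. By \eqref{hyp} and continuity, $\A(J_0)$ consists of $\{0\}$ alone. Put $\Sigma(J_0)=\A(J_0)$, and recursively choose $\Sigma(J)$ to be a maximal flag in $\A(J)$ containing $\Sigma(J^*)$.

Call $V$ \emph{new at $J$} if $V\in\Sigma(J)\setminus\Sigma(J^*)$. In that case $\Sigma(J^*)\cup\{V\}$ is a flag, so the maximality of $\Sigma(J^*)$ forces $V\notin\A(J^*)$. In other words, $\sup_{J^*}\psi_V>1$. By Lemmas \ref{poly} and \ref{cov}(1), the set
$$E(J,V)=\{t\in J^*:\psi_V(t)<\eta\}$$
has measure at most $12k^2\eta^{1/k^2}m(J)$. Let $E$ be the union of these sets over the countably many pairs $(J,V)$ with $V$ new at $J$.

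The flags increase along the dyadic intervals containing a given point $t$. Hence at most $k$ of the pairs $(J,V)$ have $t\in J$. Integrating over $t$ gives $\sum_{(J,V)}m(J)\leqslant kT$, and therefore
$$m(E)\leqslant12k^3\eta^{1/k^2}T.$$

Fix $t\in J_0\setminus E$. It remains to prove that $d(u_tx)\geqslant\eta\rho$. The flags $\Sigma(J)$ with $t\in J$ equal a single flag $\Sigma$ once $J$ is short enough. We claim:
\begin{enumerate}
\item[(i)] $\eta\leqslant\psi_V(t)\leqslant1$ for every $V\in\Sigma$;
\item[(ii)] $\psi_W(t)\geqslant\eta$ for every $W\in\A$ such that $\Sigma\cup\{W\}$ is a flag.
\end{enumerate}
Indeed, each nonzero $V\in\Sigma$ is new at some $J$ containing $t$. Then $V\in\A(J)$ and $t\notin E(J,V)$, which gives (i). For (ii), suppose that $\psi_W(t)<\eta$. By continuity, $W\in\A(J)$ for all short enough $J$ containing $t$. The maximality of $\Sigma(J)=\Sigma$ then gives $W\in\Sigma$, contrary to (i).

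\medskip
\noindent\emph{Step 2: excluding short vectors.}
Let $U$ be the largest member of $\Sigma$. We first show that
\begin{equation}\label{cent}
\|\Ad_{u_t}v\|\geqslant\eta\rho\quad\text{for every nonzero }v\in\Lambda_x\text{ with }[v,U]=0.
\end{equation}
Given such a $v$, let $V$ be the largest member of $\Sigma$ not containing $v$, and put $W=V+\R v$. Since $V\subseteq U$, Lemma~\ref{cov}(2) applies and $W\in\A$. Each member of $\Sigma$ either lies in $V$ or contains both $V$ and $v$, so $\Sigma\cup\{W\}$ is a flag. By (ii), Lemma~\ref{cov}(2) and (i),
$$\eta\leqslant\psi_W(t)\leqslant\psi_V(t)\,\frac{\|\Ad_{u_t}v\|}{\rho}\leqslant\frac{\|\Ad_{u_t}v\|}{\rho}.$$
This proves \eqref{cent}.

Next we show that $\Ad_{u_t}U$ is spanned by vectors of $\Lambda_{u_tx}$ of length at most $\kappa$. We may assume that $j=\dim U\geqslant1$. As $U$ is abelian, \eqref{cent} shows that the nonzero vectors of the lattice $\Ad_{u_t}(U\cap\Lambda_x)$ have length at least $\eta\rho$. By (i), its covolume is at most $\rho^j$. By Lemma~\ref{herm}, it has a basis of vectors of length at most
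$$H(\eta\rho)^{1-j}\rho^j\leqslant H\rho\,\eta^{1-k}\leqslant\kappa .$$

Finally, suppose that $d(u_tx)<\eta\rho$, and let $\Ad_{u_t}v$ be a shortest nonzero vector of $\Lambda_{u_tx}$. Its length is less than $\eta\rho\leqslant\kappa$. By Lemma~\ref{comm}, it commutes with the spanning vectors just found. Hence $[v,U]=0$, and this contradicts \eqref{cent}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Put
$$\eta=\Big(\frac{\epsilon}{12k^3}\Big)^{k^2},\qquad c_\epsilon=\frac{\kappa\eta^k}{Hr_0},\qquad\rho=\frac{\kappa\eta^{k-1}\delta}{Hr_0}.$$
Since $\delta\leqslant r_0$ and $\kappa<r_0$, we have $\rho\leqslant\kappa\eta^{k-1}/H$ and $\rho<\delta/H$. Let $V\in\A$ have dimension $j\geqslant1$. As $d(x)\geqslant\delta$, Lemma~\ref{herm} gives
$$f_V(0)\geqslant\delta^j/H\geqslant(\delta/H)^j>\rho^j.$$
So \eqref{hyp} holds for every $T>0$. Since $\eta\rho=c_\epsilon\delta$ and $12k^3\eta^{1/k^2}=\epsilon$, the theorem follows from Proposition~\ref{key}.
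\end{proof}

\begin{remark}
The constant above is a multiple of $\epsilon^{k^3}$, while the rank one proof in \cite{BZ} yields a multiple of $\epsilon^{k^2}$. The difference comes only from our crude bounds on dimensions and degrees. Suppose that abelian subalgebras of $\g$ have dimension at most $n$, and that $\Ad_{u_t}$ has degree at most $s\geqslant1$. Then $k$ and $k^2$ may be replaced by $n$ and $sn$ in Proposition~\ref{key}, and $c_\epsilon$ becomes a multiple of $\epsilon^{sn^2}$. For rank one semisimple groups and their products, the root space grading gives $s\leqslant4$, and $n\leqslant k/2$ by \cite{Mal}. In that case $sn^2\leqslant k^2$.
\end{remark}

\subsection{Proof of Theorem \ref{uniform}}

\begin{proof}
Put
$$\eta=\Big(\frac{\epsilon}{24k^3}\Big)^{k^2},\qquad\delta_\epsilon=\frac{\kappa\eta^k}{H},\qquad\beta_\epsilon=\frac2\eta,\qquad\rho=\frac\delta\eta .$$
Then $\delta<r_0$ and $\rho\leqslant\kappa\eta^{k-1}/H$. If \eqref{hyp} holds for some $T$, then it holds for all larger $T$. In this case Proposition~\ref{key} bounds the measure in (a) by $\epsilon T/2$, and we are done.

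Otherwise, for each integer $n\geqslant1$ there is a nonzero $V_n\in\A$ with $f_{V_n}\leqslant\rho^{\dim V_n}$ on $[0,n]$. Passing to a subsequence, we may assume that all $V_n$ have the same dimension $j$. Let $\lambda=\min(1,d(x))$. By Lemma~\ref{herm}, the lattice $V_n\cap\Lambda_x$ has covolume at least $\lambda^j/H$, and it has a basis of vectors of length at most $H\lambda^{1-j}\rho^j$. Along a further subsequence these bases converge to vectors $v_1,\dots,v_j$. The limits commute, and they lie in the closed set $\Lambda_x$. Moreover $\omega=v_1\wedge\dots\wedge v_j$ satisfies
$$\|\omega\|\geqslant\lambda^j/H,\qquad\|\Ad_{u_t}\omega\|\leqslant\rho^j\quad\text{for all }t\geqslant0 .$$
In particular, the span $V$ of the $v_i$ has dimension $j$ and belongs to $\A$.

A polynomial map that is bounded on $[0,\infty)$ is constant, so $\Ad_{u_t}\omega=\omega$ for all $t$. Hence $\Ad_{u_t}V=V$, and $f_V$ is the constant $\|\omega\|/q\leqslant\rho^j$, where $q$ is the index of $\Z v_1+\dots+\Z v_j$ in $V\cap\Lambda_x$.

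Let $L=\exp V$ and $\Delta=L\cap G_x=\exp(V\cap\Lambda_x)$. Then $L$ is a connected abelian group normalized by $\{u_t\}_{t\in\R}$. We have $L=\exp(F)\Delta$, where $F$ is a closed fundamental parallelepiped of $V\cap\Lambda_x$. Since $F$ is compact and $\Delta$ is a discrete subgroup, $L$ is closed and $\Delta$ is a lattice in it. The homomorphism $\exp:V\to L$ is a locally isometric covering, and it identifies $V/\Ad_{u_t}(V\cap\Lambda_x)$ with $L/u_t\Delta u_{-t}$. So the covolume of $u_t\Delta u_{-t}$ in $L$ is the constant
$$f_V(t)\leqslant(\delta/\eta)^j<(\beta_\epsilon\delta)^{\dim L}.$$
This is (b).
\end{proof}

\end{document}
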